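# Primitive flag-transitive generalized hexagons and octagons are classical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite thick generalized hexagon or octagon is classical if it has a flag-transitive automorphism group that is primitive on points and on lines. This completes the classification begun by Schneider and Van Maldeghem. For parabolic point stabilizers we need only point-primitivity, which solves a problem of Glasby, Pierro and Praeger.

## 1. Introduction

Throughout, Γ is a finite thick generalized $n$-gon with $n\in\{6,8\}$, and $G\le\operatorname{Aut}\Gamma$. The *classical* examples are the buildings of $G_2(q)$, ${}^3D_4(q)$ and ${}^2F_4(q)$.

Schneider and Van Maldeghem [18] proved that if $G$ is flag-transitive, point-primitive and line-primitive, then $G$ is almost simple of Lie type. They left the classification of the polygons open. The best results since then are the following.

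- Bamberg, Glasby, Popiel, Praeger and Schneider [2] obtained the same conclusion from point-primitivity alone.
- Morgan and Popiel [17] showed that a point-primitive group with socle a simple Suzuki or Ree group has socle ${}^2F_4(q)$ and acts on its classical octagon.
- Glasby, Pierro and Praeger [10] excluded subspace stabilizers for socle $\mathrm{PSL}_m(q)$. They posed the general parabolic case as Problem 1.3, and reported partial results of Pierro and Popiel for $G_2(q)$.

A full classification was known under the much stronger hypothesis of distance-transitivity [5]. We prove two theorems.

**Theorem A.** *If $G$ is flag-transitive, point-primitive and line-primitive, then Γ is classical, and the socle of $G$ is the corresponding group $G_2(q)'$, ${}^3D_4(q)$ or ${}^2F_4(q)'$.*

**Theorem B.** *If $G$ is point-primitive with socle $T$, and a point stabilizer in $T$ is parabolic, then Γ is the building of $T$. In particular Γ is classical.*

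Burness, Feng and Lu [6] recently proved the analogue of Theorem A for quadrangles. Together with the Feit–Higman theorem, the two results give the following.

**Corollary.** *For every $n\ge4$, a finite thick generalized $n$-gon with a flag-transitive, point-primitive and line-primitive group is classical.*

We do not settle the classification under flag-transitivity alone or point-primitivity alone.

The main tool is Lemma 3.1, a special case of the trace–rank identity that Ishida [12] applied to Moore graphs. It forces large factors of the number of points to divide certain conjugacy class sizes. We combine this with Sylow arguments and with comparisons of $p$-parts in the spirit of Kantor [13]. The classification of finite simple groups enters through the cited results. No computer calculation is used.

We write $m_p$ for the $p$-part of $m$, and $L_m^{+}=\mathrm{PSL}_m$, $L_m^-=\mathrm{PSU}_m$. We regard $\mathrm{Sp}_4(2)'$, $G_2(2)'$ and ${}^2G_2(3)'$ as $L_2(9)$, $L_3^-(3)$ and $L_2(8)$.

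## 2. Polygons

For the standard facts below, see [4, §6.5] and [20]. Let Γ have order $(s,t)$, and put
$$u=\sqrt{st},\qquad \kappa=(s+1)(t+1),\qquad\text{so that}\quad (u+1)^2\le\kappa\le\tfrac94u^2.$$
Let $\Lambda=\{\pm u\}$ if $n=6$, and $\Lambda=\{0,\pm\sqrt2u\}$ if $n=8$. By the Feit–Higman theorem, $\Lambda\subset\mathbb Z$. For $\omega\in\Lambda$ put
$$\theta_\omega=s+t+\omega,\qquad \phi_\omega=\kappa-\theta_\omega=u^2-\omega+1,\qquad \Phi=\prod_{\omega\in\Lambda}\phi_\omega .$$
The numbers of points, lines and flags are
$$v=(s+1)\Phi,\qquad b=(t+1)\Phi,\qquad N=\kappa\Phi .$$
If $C$ is the point–line incidence matrix, then $M=CC^{\mathsf T}$ has eigenvalues $\kappa$ (simple), the $\theta_\omega$, and $0$.

We use the following facts without further comment.

- The $\phi_\omega$ are odd, pairwise coprime and prime to $st$.
- If $n=6$, then $t\le s^3$ and $s\le t^3$. No $\phi_\omega$ is a square, $9\nmid\Phi$, and every prime divisor of Φ other than 3 is $1\bmod 3$.
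- If $n=8$, then $st$ is even and $\Phi>2\phi_\omega^2$ for all ω.
- If a prime $p$ divides $s+1$, $t+1$ and Φ, then $n=6$ and $p=3$.

Suppose a $p$-group with $p\nmid st$ fixes a flag. Its fixed subgraph is convex, with valencies congruent to $s+1$ and $t+1$ modulo $p$. No valency equals 1, so this subgraph is a weak (possibly non-thick) sub-$n$-gon.

A proper weak subhexagon with $F$ points is of one of two kinds [20, §1.6].

The first kind has an order $(s',t')$ with $s',t'\ge1$. Then $s't'\le u$ by Thas [19], so
$$F=(s'+1)(1+s't'+s'^2t'^2),\qquad \frac vF\ge\frac{s+1}{s'+1}(u^2-u+1).\tag{1}$$

The second kind is obtained from $K_{a,c}$ by replacing each edge with a path of length 3, where $a\le s+1$ and $c\le t+1$. Then
$$F=a(c+1),\qquad \frac vF\ge\frac{\Phi}{t+2}.\tag{2}$$

**The Tits group.** Suppose $G$ is point-primitive with socle ${}^2F_4(2)'$. Then Φ divides $3^3\cdot5^2\cdot13$, which forces $n=8$ and $st=8$. So $v$ is 1755 or 2925, and the action on points is the classical one [9]. This action has a unique invariant graph of valency $s(t+1)=10$ or $12$, respectively. Hence Γ is classical. We exclude this socle from now on.

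## 3. Traces

**Lemma 3.1** (cf. [12]). *Consider a finite point–line geometry for which $M=CC^{\mathsf T}$ has integer eigenvalues. Let $g$ be an automorphism of prime order $p$ fixing no flag. Then $g$ has trace zero on the sum of the eigenspaces whose eigenvalues lie in any given nonzero class modulo $p$.*

*Proof.* For a $\mathbb Z_p\langle g\rangle$-lattice $W$, put $\overline W=W^g/(1+g+\dots+g^{p-1})W$. For a permutation lattice, $\overline W$ has the fixed elements as an $\mathbb F_p$-basis, and an equivariant matrix induces its submatrix on the fixed elements. Thus $C$, and hence $M$, induces zero.

By the Chinese remainder theorem, the eigenspaces in question cut out a direct summand $W$ of the point lattice, and $M$ is invertible on $W$. So $\overline W=0$. By Krull–Schmidt, $W$ is a sum of trivial and regular lattices. No trivial summand can occur, so the trace is zero. ∎

Let $\chi_\omega$ be the character of the $\theta_\omega$-eigenspace. For $i\ge1$ put
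$$Y_i(g)=\operatorname{tr}(gM^i)=\kappa^i+\sum_\omega\theta_\omega^i\chi_\omega(g).$$

**Lemma 3.2.** *If $n=6$ and $st$ is odd, every involution fixes a flag.*

*Proof.* Suppose the involution $g$ fixes no flag. A point and a line are joined by a unique shortest path, so by duality we may assume that $g$ fixes no line. Let it fix $F$ points.

No point is moved to a collinear point. Exactly $Fs(t+1)$ points are moved to distance 4, because the midpoint must be fixed. Hence $Y_1=F(t+1)$ and $Y_2=F(t+1)(2s+t+1)$, which gives
$$Y_2-2(s+t)Y_1=F(1-t^2)\le0.$$
The two $\theta_\omega$ are odd and κ is even, so Lemma 3.1 gives $\chi_u(g)+\chi_{-u}(g)=0$. The same expression therefore equals $\kappa(\kappa-2s-2t)=(s^2-1)(t^2-1)>0$, a contradiction. ∎

The number $Y_i(g)$ counts walks of length $2i$ from a point to its image. Suppose $G$ is flag-transitive and $D$ is a normal subset of $G$. Sorting these walks by their first flag gives
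$$N\ \Big|\ \sum_{g\in D}Y_i(g).\tag{3}$$

**Lemma 3.3.** *Let $G$ be flag-transitive and let $p\nmid2st$ be prime. Let $D$ be a normal subset of $G$ consisting of elements of order $p$ that fix no flag.*

(a) *If $p\mid\kappa$, the product of those $\phi_\omega$ that are prime to $p$ divides $|D|$.*

(b) *If $p\nmid\kappa$ and $p\mid\phi_\omega$, then $\kappa\Phi/\phi_\omega$ divides $|D|(\kappa+\omega-\omega')$ for some $\omega'\in\Lambda\setminus\{\omega\}$.*

*Proof.* The $\theta_\omega$ are distinct modulo $p$. Apply Lemma 3.1 to $g\in D$.

(a) If $p\nmid\Phi$, all $\chi_\omega(g)$ vanish and $Y_1=\kappa$. If $p\mid\phi_\omega$, all but possibly $\chi_\omega(g)$ vanish, and $Y_2-\theta_\omega Y_1=\kappa\phi_\omega$.

(b) Here $\theta_\omega\equiv\kappa\not\equiv0$, so $\chi_\omega(g)=-1$. Choose $\omega'\ne\omega$, with $p\mid\theta_{\omega'}$ if possible. Any remaining character vanishes on $g$, so $Y_2-\theta_{\omega'}Y_1=\phi_\omega(\kappa+\omega-\omega')$.

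In both cases the result follows from (3). ∎

**Lemma 3.4.** *Let Δ be a finite weak hexagon or octagon of order $(s,t)$, with a flag-transitive automorphism group $G$. Suppose $G$ has an abelian normal $p$-subgroup $A\neq1$ that is semiregular on flags, where $p\nmid2st$. Then Δ is a hexagon and, up to duality, $(s,t)=(m,1)$ with $p=m^2+m+1$. If $m\ge2$, then $G$ is regular on flags.*

*Proof.* We first use a commuting argument as in [18, Lemma 3.2]. Suppose the point stabilizers in $A$ are nontrivial. Take distinct points $x,y$ on a line $L$, and nontrivial $a\in A_x$, $a'\in A_y$. Neither fixes $L$, so
$$x,\ L,\ y,\ La',\ xa',\ Laa',\ ya,\ La,\ x$$
is a closed non-backtracking walk of length 8, which is impossible. Thus $A$ is semiregular on points, and dually on lines.

Suppose Δ is thick, and use the notation of §2 for Δ. Then $|A|$ divides $\Phi\gcd(s+1,t+1)$. Apply Lemma 3.3 with $D=A\setminus\{1\}$.

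*Suppose $p\mid\kappa$.* Let ψ be the product in Lemma 3.3(a). Since $|A|-1$ is even, $2\psi<|A|$. If $p\mid\gcd(s+1,t+1)$, then $|A|\le3(u+1)<2\psi$; this includes $u=2$, where $\psi=7$. Otherwise $|A|$ divides some $\phi_\omega$, and $\phi_\omega\le2\psi$. Both are contradictions.

*Suppose $p\nmid\kappa$.* Then $|A|$ divides some $\phi_\omega$, and $\kappa\Phi/\phi_\omega$ divides the positive integer $R=(|A|-1)(\kappa+\omega-\omega')$.

- If $n=8$, then $R<2\kappa\phi_\omega$, which is too small.
- If $n=6$ and $\omega=u$, then $R\le(u^2-u)(\kappa+2u)<\kappa(u^2+u+1)$.
- If $n=6$ and $\omega=-u$, then $R$ is too small unless $|A|=u^2+u+1$. In that case $R=(u^2+u)(\kappa-2u)$ lies strictly between $\kappa(u^2-u+1)$ and twice that number.

So Δ is not thick, and we may assume it has order $(m,1)$. If $m=1$, then Δ is an ordinary polygon, so $n=6$ and $p=3$. If $m\ge2$, then Δ is the subdivided incidence graph of a projective plane or generalized quadrangle of order $(m,m)$. A subgroup of index 2 in $G$, containing $A$, is flag-transitive on that geometry.

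For a plane, Kantor's theorem [13] says that this subgroup either contains $\mathrm{PSL}_3(m)$, or is a flag-regular Frobenius group with $m^2+m+1$ prime. The existence of $A$ forces the second alternative, with $p=m^2+m+1$.

A quadrangle has $(m+1)(m^2+1)$ points, and $M$ has eigenvalues $(m+1)^2$, $2m$ and $0$. If $|A|$ divides $m+1$, Lemma 3.1 gives $Y_1=(m+1)^2$ on $D$, so $m^2+1$ divides $|A|-1$ by the analogue of (3). If $|A|$ divides $m^2+1$, it gives $Y_1=m^2+1$, so $(m+1)^2$ divides $|A|-1$. Both are impossible. ∎

## 4. Proof of Theorem B

Let $T$ have characteristic $p$ and Coxeter system $(W,S)$, with Coxeter matrix $(m_{ij})$. Identify the points of Γ with the residues of some type $I\subset S$ in the building of $T$. By maximality of a point stabilizer, $G$ is transitive on $S\setminus I$.

Call a panel Π *external* if its type is not in $I$. Its chambers lie in distinct points, forming a set $\overline\Pi$ on which $T_\Pi$ is 2-transitive. The group $G$ is transitive on external panels.

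**Claim.** *If a point $x$ lies on a line $L$, there is an external panel Π with $x\in\overline\Pi\subseteq L$.*

Choose $y\in L\setminus\{x\}$ at minimal gallery distance from $x$, and a minimal gallery $c_0,\dots,c_l$ from $x$ to $y$. Its last panel Π is external. The chambers of Π other than $c_{l-1}$ all have the same Weyl distance from $c_0$, so they lie in one orbit of $T_{c_0}\le T_x$. Hence some $y'\in\overline\Pi\setminus\{x,y\}$ is also collinear with $x$.

Suppose $y$ and $y'$ are not collinear. Then $O_p(T_\Pi)$ fixes their unique common neighbour $x$, and being a $p$-group it fixes a chamber of $x$. The chambers fixed by $O_p(T_\Pi)$ are exactly those of Π, so $x\in\overline\Pi$. But then 2-transitivity makes $y$ and $y'$ collinear.

So $y$ and $y'$ are collinear, as are all pairs in $\overline\Pi$. Since Γ has no triangles, $\overline\Pi\subseteq L$. The point containing $c_{l-1}$ is closer to $x$ than $y$ is, so it equals $x$. This proves the claim.

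In particular, every external panel spans a line. Fix a chamber $c$ of $x$. For $i\notin I$, let $L_i$ be the line spanned by the $i$-panel of $c$. Its stabilizer in $T$ is a standard parabolic subgroup, of type $J_i\ni i$ say. By the claim, every line through $x$ is a $T_x$-image of some $L_i$.

Suppose $I\subseteq J_i$ for all $i\notin I$. Then $3\le t+1\le|S\setminus I|$. So $W$ has type $D_4$, the set $S\setminus I$ consists of the three end nodes, and the $L_i$ are distinct. Two commuting end nodes now give a quadrangle in Γ, which is impossible.

Hence there are $i\notin I$ and $j\in I\setminus J_i$. Map each chamber to the flag consisting of its point and the line spanned by its $i$-panel. An $i$-adjacency changes exactly the point, and a $j$-adjacency changes exactly the line. An apartment of an $\{i,j\}$-residue therefore gives a closed non-backtracking walk of length $2m_{ij}$. Thus $m_{ij}\ge n\ge6$, which forces $S=\{i,j\}$, $I=\{j\}$ and $J_i=\{i\}$. By the claim, Γ is the building of $T$. ∎

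## 5. Groups of Lie type

In this section $T$ is a simple group of Lie type over $\mathbb F_q$, $q=p^f$, and is not a Suzuki or Ree group. Let $r$ and $h$ be the rank and Coxeter number of the ambient algebraic group. Let $U$ be a Sylow $p$-subgroup and $d=|\operatorname{Inndiag}(T):T|$. Then
$$|U|=q^{rh/2},\qquad |T|<q^r|U|^2/d,\qquad\text{and}\quad |T|>0.97\,q^r|U|^2/d\ \text{ if }q\ge7.\tag{4}$$
If $p\ge5$, then $U$ has nilpotency class $h-1$. The groups with $h\le3$ are $L_2(q)$ and $L_3^\epsilon(q)$.

### Root subgroups

The following facts are standard; see [11, Chapters 2–3].

Let $Z\le Z(U)$ be the highest long root subgroup, of order $q$. Put $Q=O_p(N_T(Z))$ and write $|Q|=q^{2e-1}$. Distinct conjugates of $Z$ meet trivially. They either generate a $p$-group, or are *opposite* and generate $\mathrm{(P)SL}_2(q)$. The group $Q$ is regular on the conjugates opposite to $Z$.

If $p$ is odd and $h\ge3$, then $Z\le[U,U]$. If $p\ge5$, commutation is a nondegenerate alternating form on $Q/Z$.

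Let $D$ be the set of nontrivial elements in the conjugates of $Z$.

| $T$ | $\log_q\lvert U\rvert$ | $e$ | $\lvert D\rvert$ |
|---|---|---|---|
| $L_m^\epsilon$ | $m(m-1)/2$ | $m-1$ | $(q^m-\epsilon^m)(q^{m-1}-\epsilon^{m-1})/(q-\epsilon)$ |
| $\mathrm{PSp}_{2l}$, $l\ge2$ | $l^2$ | $l$ | $q^{2l}-1$ |
| $\Omega_{2l+1}$, $l\ge3$ | $l^2$ | $2l-2$ | $(q^{2l}-1)(q^{2l-2}-1)/(q^2-1)$ |
| $\mathrm P\Omega^\epsilon_{2l}$, $l\ge4$ | $l(l-1)$ | $2l-3$ | $(q^l-\epsilon)(q^{l-2}+\epsilon)(q^{2l-2}-1)/(q^2-1)$ |
| $G_2$ | 6 | 3 | $q^6-1$ |
| ${}^3D_4$ | 12 | 5 | $(q^2-1)(q^8+q^4+1)$ |
| $F_4$ | 24 | 8 | $(q^4+1)(q^{12}-1)$ |
| $E_6^\epsilon$ | 36 | 11 | $(q^4+1)(q^6+\epsilon q^3+1)(q^{12}-1)$ |
| $E_7$ | 63 | 17 | $(q^6+1)(q^{14}-1)(q^{18}-1)/(q^4-1)$ |
| $E_8$ | 120 | 29 | $(q^6+1)(q^{10}+1)(q^{12}+1)(q^{30}-1)$ |

In all cases $e\ge r$, $|D|<q^{2e+1}/(q-1)$ and $|D|<|U|^2$. For odd $q$ we have $8\mid|D|$. For odd $q$ and $h\ge4$,
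$$|D|<|U|,\quad\text{or else}\quad T=L_4^\epsilon(q),\ \ |D|<\tfrac32|U|,\ \ 16\mid|D|.\tag{5}$$

### Non-parabolic subgroups

For the rest of this section, $H$ is the intersection with $T$ of a core-free maximal subgroup of an almost simple group with socle $T$. We assume that $H$ is not parabolic.

We use the Borel–Tits theorem in this form: a $p$-subgroup $X$ with $X=O_p(N_T(X))$ is the unipotent radical of the parabolic subgroup $N_T(X)$.

**Lemma 5.1.** *We have $O_p(H)=1$, and $H$ contains no nontrivial unipotent radical. In particular $p$ divides $|T:H|$.*

*Proof.* If $O_p(H)\ne1$, maximality gives $H=N_T(O_p(H))$, and $H$ is parabolic by Borel–Tits.

Next we show by induction that a subgroup $Y$ generated by unipotent radicals has a parabolic normalizer $P$ (possibly $T$) with $O_p(P)\le Y$. Adjoin a further radical $X'=O_p(P')$. The group $X'(P\cap P')$ is parabolic, with radical $X'(O_p(P)\cap P')\le\langle Y,X'\rangle$. It normalizes $\langle Y,X'\rangle$, which gives the induction step.

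If $H$ contained a nontrivial radical $X$, then $Y=\langle X^H\rangle\trianglelefteq H$ would therefore have $O_p(Y)\ne1$, a contradiction. ∎

**Lemma 5.2.** *Let $1\ne g\in Z\cap H$ have $F$ fixed points on $T/H$. Then*
$$\frac{|T:H|}{F}<\Big(\frac q{q-1}\Big)^2\,|Q:Q\cap H|\,\frac{|g^T\cap Z|}{|g^T\cap Z\cap H|}.$$

*Proof.* By the Baer–Suzuki theorem, $\langle g,g^y\rangle$ is not a $p$-group for some $y\in H$. Then $Z^y$ is opposite to $Z$, and its conjugates under $Q\cap H$ are distinct. Thus $|g^T\cap H|\ge|Q\cap H|\,|g^T\cap Z\cap H|$. Now use $|T:H|/F=|g^T|/|g^T\cap H|$ and $|g^T|=|g^T\cap Z|\,|D|/(q-1)$. ∎

**Fact 5.3** ([3, Tables 8.1–8.6 and 8.8–8.11]). *Let $q$ be odd and $h\le3$. Then one of the following holds.*

1. *$H$ is a torus normalizer. It contains an abelian $p'$-subgroup of order at least $(q-1)^r/3$, and is dihedral of order $q\pm1$ if $h=2$.*
2. *$q=q_0^a$ with $a$ prime, and $L_{r+1}^{\epsilon'}(q_0)\le H\le\mathrm{PGL}^{\epsilon'}_{r+1}(q_0)$, where $\epsilon'=\epsilon$ if $a$ is odd.*
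3. *$h=3$ and $H$ has type $\mathrm{GL}_2^\epsilon(q)$ or $\mathrm{SO}_3(q)$. Here $|H|_p=q$, and $|T:H|$ divides $q^2(q^3-\epsilon)$.*
4. *$f\le2$, and $H$ is $A_4$, $S_4$ or $A_5$ (for $h=2$), or $3^2{:}Q_8$, $3^2{:}Q_8.3$, $L_2(7)$, $A_6$, $A_6.2$ or $A_7$ (for $h=3$).*

*For $p\ge7$, the groups occurring in 1 and 4 are $p'$-groups. In all four cases*
$$|T:H|<\tfrac98\,|T:H|_p^3.\tag{6}$$
*Also, if $T=L_4^\epsilon(q)$ and $p\ge7$, then $|H|_p\le q^2$ or $|H|_p\ge q^3$.*

**Lemma 5.4.** *Let $p\ge7$.*

(a) *We have $|H|\ge|H|_p^2$.*

(b) *If $q=p$, $h\ge4$ and $V:=|T:H|_p\ge p^r$, then $|T:H|<V^{5/2}$.*

*Proof.* By the reduction theorems for maximal subgroups, $H$ is almost simple or belongs to an explicit list. For classical groups see [1], [14, Chapter 4] and [3, Table 8.50]. For exceptional groups see [16, Theorem 2] and the tables in [7, 15].

We need only one consequence of these lists: $H$ has a subnormal series whose factors are $p'$-groups or almost simple groups. The one exception is the subgroup of type $\mathrm{GL}_1^\epsilon(q^p).p$ in $L_p^\epsilon(q)$. It has $|H|_p=p$ and $|H|>p^{5/2}$, and we treat it as a single factor.

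An almost simple factor $A$ whose socle is not of Lie type in characteristic $p$ satisfies $|A|\ge|A|_p^{5/2}$. This follows from the order formulae. For socle $A_m$, use $|A|_p\le7^{(m-1)/6}$. For sporadic socles, use [9]. For Lie type of rank $r_1$ over $\mathbb F_{q_1}$, with Weyl group $W_1$, use $|\operatorname{Inndiag}|_p\le(q_1+1)^{r_1}|W_1|_p$; the rest of $|A|_p$ comes from field automorphisms.

Now let $A$ be a factor with socle $S$ of Lie type in characteristic $p$, with parameters $q_1,r_1,h_1,d_1$. Put $\alpha=|A:S|_p$. This comes from field automorphisms, so $q_1\ge7\alpha^6$. By (4), $|A|\ge|A|_p^2$. Multiplying over all factors proves (a).

For (b), comparison of nilpotency classes gives $h_1\le h$. Put $\nu=1/(h-2)$ and $\sigma=r_1(1-\nu h_1/2)$. Provided $\sigma\ge1/2$, (4) gives
$$\frac{|A|}{|A|_p^{2+\nu}}\ge\frac{0.97\,q_1^\sigma}{d_1\alpha^{1+\nu}}\ge\frac{0.97\cdot7^\sigma}{d_1}.\tag{7}$$
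We estimate σ as follows.

- If $h\ge6$, then $\sigma\ge r_1/4$. For the types $A_1,A_2,B_2,G_2$ we have the bounds $\sigma\ge\frac34,\frac54,1,\frac12$.
- If $h=5$, then $|H|_p\le p^6$. So $S$ has type $A_1,A_2,B_2$ or $A_3$, with $\sigma=\frac23,1,\frac23,1$.
- If $h=4$, then $|H|_p\le p^3$. So $S$ has type $A_1$ or $A_2$, with $\sigma=\frac12$.

The right side of (7) is thus at least 1, except possibly for type $A_2$ when $h=4$. There is at most one such factor, its ratio exceeds $1/2$, and $d\ge2$ in that case. Hence $|H|\ge|H|_p^{2+\nu}/d$, and
$$|T:H|<p^r|U|^{-\nu}V^{2+\nu}=p^{r(1/2-\nu)}V^{2+\nu}\le V^{5/2}.\qquad∎$$

## 6. Theorem A: set-up and characteristic 2

Assume the hypotheses of Theorem A. By [18], $G$ is almost simple with socle $T$ of Lie type, and $T$ is transitive on points and on lines. By [17] and §2, we may assume that $T$ is as in §5.

Fix a flag $(x,L)$. By Theorem B and its dual, we may assume that neither $T_x$ nor $T_L$ is parabolic. Lemma 5.1 then shows that $p$ divides $v$ and $b$, so $p\nmid st$. These assumptions are self-dual. We shall show that they force $s=t=2$ and $T=L_3^-(3)$.

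**Proposition 6.1.** *The prime $p$ is odd.*

*Proof.* Suppose $p=2$. Then $st$ is odd and $n=6$. Take $1\ne g\in Z$. By Lemma 3.2, $g$ fixes a weak subhexagon with all valencies even. Let $F$ be its number of points, which is even.

The group $U$ has an orbit of length at most $F_2$ on these points. Apply Lemma 5.2 to the stabilizer $H$ of a point in that orbit, and put $q_0=|Z\cap H|$. All nontrivial elements of $Z$ are conjugate and $q/q_0\le F_2$. Treating $q=2$ and $q\ge4$ separately, we obtain
$$\frac vF<\frac{q^2F_2}{(q-1)(q_0-1)}\le\frac83F_2^2.\tag{8}$$
The dual inequality also holds.

Suppose the subhexagon has an order $(s',t')$, with $s'\le t'$ say. Then $F_2\le s'+1$. If $s'=1$, (1) gives $v/F\ge14$. If $s'\ge3$, it gives $v/F\ge s'^4-s'^2+1$. Both contradict (8).

So (2) applies, and we may assume $s\le t$. Then $F_2$ is a power of 2 not exceeding $s+1$, and $\Phi/(t+2)<\frac83F_2^2$. The left side increases with $t$. The inequality fails for $s\ge7$, for $s=5$, and for $(s,t)=(3,27)$. Hence $s=t=3$.

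By connectivity, a flag stabilizer is now a $\{2,3\}$-group, so $|T|=2^i3^j\cdot7\cdot13$. But by the order formulae, a group as in §5 with $p=2$ and order divisible by 13 has order divisible by 5, or is ${}^3D_4(q)$ and has order divisible by 49. This is a contradiction. ∎

## 7. Flag stabilizers have order prime to $p$

**Proposition 7.1.** *The group $T_x\cap T_L$ is a $p'$-group.*

*Proof.* Suppose it has a Sylow $p$-subgroup $X\ne1$. Let Δ be the weak subpolygon fixed by $X$. By Sylow's theorem, $N_G(X)$ is flag-transitive on Δ, and every $p$-subgroup of $N_T(X)/X$ is semiregular on the flags of Δ.

By Lemma 5.1 and Borel–Tits, $O_p(N_T(X))/X\ne1$. Apply Lemma 3.4 to its centre. We find that $n=6$ and, up to duality, Δ has order $(m,1)$, where
$$p=m^2+m+1,\qquad s\equiv m,\quad t\equiv1\pmod p.$$
Thus $p\nmid\kappa$, and $X$ is a Sylow subgroup of both $T_x$ and $T_L$. Choose $U\ge X$ and put $V=|U:X|=\Phi_p$.

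*Step 1: $Z\not\le X$.* Otherwise let $1\ne g\in Z$ fix $F$ points. Lemma 5.2 gives $v/F<(q/(q-1))^2V$, and dually.

If $p=3$, then $V=3$ and $s,t\ge4$. So (1) and (2) give $v/F\ge13>27/4$, a contradiction.

If $p\ge7$, every line fixed by $g$ has at least $m+1\ge3$ fixed points. So the fixed subhexagon has an order $(s',t')$. Multiplying (1) by its dual, and using $(s'+1)(t'+1)\le2(u+1)$, gives
$$\frac{u+1}2<\Big(\frac{49}{36}\cdot\frac{u^2+u+1}{u^2-u+1}\Big)^2 .$$
Hence $u\le6$, and the congruences force $(s,t,p)=(2,8,7)$. But then $V=7$ and $v/F\ge13>\frac{49}{36}V$, a contradiction.

*Step 2: $p\ge7$.* If $p=3$, then $|U:X|=3$, so $[U,U]\le X$. Step 1 forces $T=L_2(q)$, and then (6) gives $v<31$, which is impossible.

*Step 3: $Z\cap X=1$ and $q=p$.* The group $XZ/X$ is semiregular on the $2(m+1)p$ flags of Δ, so it has order $p$.

Suppose $1\ne g\in Z\cap X$. By Baer–Suzuki, some $T_x$-conjugate of $g$ lies in a root subgroup opposite to $Z$. By Dickson's theorem, these two elements generate a subfield subgroup of the corresponding $\mathrm{(P)SL}_2(q)$. So some $y\in N_{T_x}(Z)$ acts on $Z$ by $z\mapsto z^4$. Since $X$ is a Sylow subgroup of $C_{T_x}(Z)$, the Frattini argument lets us assume that $y$ normalizes $X$.

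The group induced on Δ is flag-regular, and $x$ has valency 2 in Δ. So $y^2$ acts trivially on Δ, and therefore centralizes $XZ/X$. This gives $16\equiv1\pmod p$, a contradiction. Hence $Z\cap X=1$ and $q=|XZ/X|=p$.

*Step 4: the contradiction.* By Step 3, $X\cap Q$ embeds in $Q/Z$ as a totally isotropic subspace. Thus $V\ge|Q:Q\cap X|\ge p^e\ge p^r$.

We have $s\ne t$, and by duality we may now assume $s>t$. Then $s>u\ge4$ and $s\mid(s-u)^2$, so $s\ge u+3$. Consequently
$$v\ge(u+4)\Phi>(u^2+u+1)^{5/2}\ge V^{5/2}.$$
For $h\ge4$ this contradicts Lemma 5.4(b). For $h=3$ we have $V=p^2$, so $u^2+u+1\ge3V$ because no $\phi_\omega$ is a square. Then $v>3^{5/2}p^5$, whereas Fact 5.3 gives $v\le p^2(p^3+1)$. For $h=2$ we have $X\le Z$, contrary to Step 3. ∎

## 8. Completion of the proof of Theorem A

By Proposition 7.1, $U$ is semiregular on flags, so $|U|$ divides $\kappa\Phi$.

If $p\mid\kappa$, the conclusion of Lemma 3.3(a) holds for the set $D$ of long root elements. For $G_2(3^f)$, the union of the $G$-conjugates of $D$ may have size $2|D|$, but this does not affect an odd divisor.

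If $p\nmid\Phi$, this gives $8\Phi\le|D|<|U|^2\le\kappa^2<6u^4$, which is false. So $p$ divides a unique factor $\phi=\phi_\omega$. Put $\psi=\Phi/\phi$.

### 8.1. The case where $|U|$ divides Φ

We have $|G|\ge N>\phi^3/2$, and $N>2\phi^3$ if $n=8$.

If $h\ge3$, then $|G|<2f|U|^{8/3}$ and $|U|\ge q^3$. For $n=8$ this gives $q<f$, which is absurd. For $n=6$ it gives $q<4f$, so $q=3$, contrary to $9\nmid\Phi$.

If $T=L_2(q)$, then $T_x$ is a $p'$-group of index $v\ge3\Phi>q^2$. By Fact 5.3 it is $A_4$, $S_4$ or $A_5$, so $f\le2$ and $q>24$. Now $N<2q^3$ forces $n=6$ and $\phi=q$, so $|\omega|\ge5$. The number $\psi=\omega^2+\omega+1$ divides $q^2-1$, which is congruent to $-4\omega-5$ modulo ψ. This is impossible for $|\omega|\ge5$.

So $|U|\nmid\Phi$, and hence $p\mid\kappa$. From now on
$$|D|=j\psi,\qquad\text{where }|D|_2\text{ divides }j,\text{ so that }j\ge8.\tag{9}$$

### 8.2. The case $n=6$, $p=3$

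Since $st$ is a square, $s\equiv t\equiv2\pmod 3$. Then $\kappa<2.1\psi$, as one checks for $\{s,t\}=\{2\}$, for $\{s,t\}=\{2,8\}$ and for $s,t\ge5$. So $|U|\le3\kappa<6.3\psi$. For $h\ge4$ this contradicts (5) and (9).

For $h\le3$, assume $s\le t$. By (6),
$$(s+1)s^4<\tfrac98\big(3(s+1)_3\big)^3,$$
which forces $s=2$ and $t\in\{2,8\}$. Thus $|U|\le81$ and $7\mid|T|$, so $T$ is $L_2(27)$ or $L_3^-(3)$.

For $L_2(27)$, the indices in Fact 5.3 are 351, 378 and 819, whereas $b\in\{63,2457\}$. So $T=L_3^-(3)\cong G_2(2)'$, and $t=2$ because $13\nmid|T|$. Every hexagon of order $(2,2)$ is classical [8], so Theorem A holds in this case.

In all remaining cases we may assume, by duality, that $p\mid t+1$ and $p\nmid s+1$. Then $T_L$ is a $p'$-group. Put
$$V=v_p=\phi_p,\qquad\phi=kV,\qquad\pi=|T_x|_p .$$
Thus $|U|=\pi V$, and $\pi>1$ divides $t+1$.

### 8.3. The case $n=8$

Suppose $h\le3$. Then (6) gives $3\Phi\le v<\frac98V^3$. This fails for $u^2\ge18$, since $V\le\phi$. It also fails for $u^2=8$, where $\kappa=15$, $V\le9$ and $\Phi=585$.

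Suppose $h\ge4$, and let $\mu=u^2-\sqrt2u+1$ be the smallest $\phi_\omega$. Then $t+1\le\mu$ and $\phi\le\frac{13}5\mu$. By (5) and (9), $8\mu^2\le|D|<\frac32|U|<4\mu^2$, a contradiction.

### 8.4. The case $n=6$, $p\ge7$

Here $\phi=\omega^2-\omega+1$, $\psi=\omega^2+\omega+1$ and $p\equiv1\pmod3$. Since $p\mid s^2-s+1$, we have $s\ge3$, and so $v>4u^4$.

The number $\min(\pi,V)$ divides $t+1$. It also divides $\kappa-\phi-(t+1)=s+\omega-1$, which is nonzero because $s\mid u^2$. Using the first divisibility when $t\le u$ and the second otherwise, we get
$$\min(\pi,V)\le2u.\tag{10}$$
If $u\ge11$, then $\phi\le1.2\psi$ and $u\le1.05\sqrt\psi$.

**Lemma 8.1.** *If $u\ge11$, $\pi\le2u$ and $|U|\equiv\pm1\pmod\psi$, then $|U|<4\psi$.*

*Proof.* Modulo ψ we have $\pm k\equiv\pi\phi\equiv-2\omega\pi$. Multiplying by $\omega+1$ gives $\pm k(\omega+1)\equiv2\pi$. The two sides are unequal integers, since $p\nmid k(\omega+1)$. Hence $k|\omega+1|\ge\psi-4u$, which gives $k\ge u-4$. Therefore $|U|=\pi\phi/k\le2.4u\psi/(u-4)<4\psi$. ∎

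**Groups with $h\le3$.** Since $\pi>1$, the group $T_x$ is as in case 2 or 3 of Fact 5.3.

In case 3, $V=q^2$ and $\pi=q$. As φ is not a square, $k\ge3$, and so $u\ge11$. The number $v/V=(s+1)k\psi\ge12\psi$ divides $q^3-\epsilon=|U|-\epsilon$. With (10), this contradicts Lemma 8.1.

In case 2 with $a=2$, we have $\pi=V\le2u$. So $v>V^4/4$, contrary to (6).

In case 2 with $a$ odd, $V$ is a square. So $k\ge3$, $u\ge11$ and $\Phi>7V^2$. Since $f\ge3$, the $p'$-group $T_L$ is a torus normalizer. An abelian $p'$-subgroup of $T_x$ has order at most $(q_0+1)^r$. Hence
$$s+1\ge\frac{(q-1)^r}{3(q_0+1)^r}>\frac14\Big(\frac q{q_0}\Big)^r .$$
But (4) gives $v<1.04(q/q_0)^rV^2$. So $\Phi<5V^2$, a contradiction.

**Groups with $h\ge4$.** We first show that $\pi\le V$. Otherwise $V\le2u$ by (10), and Lemma 5.4(a) gives $4u^4<v<q^rV^2\le4u^2q^r$. Then $u^4<q^{2r}\le|U|\le2u(t+1)<2u^3$, which is absurd.

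Hence $\pi\le2u$ and $7^4\le|U|\le2u\phi$, so $u\ge11$. By (9), $\psi\le|D|/8<\frac7{48}q^{2e}$. It follows that
$$\pi\le2u<q^e,\qquad |U|\le2.52\,\psi^{3/2}<q^{3e}.\tag{11}$$
By the table in §5, $T$ is one of
$$\mathrm{PSp}_4,\quad G_2,\quad L_4^\epsilon,\quad L_5^\epsilon,\quad\Omega_7,\quad \mathrm P\Omega_8^\epsilon,\quad{}^3D_4,\quad\Omega_9,\quad\mathrm P\Omega_{10}^\epsilon .$$

For $\mathrm{PSp}_4(q)$ and $G_2(q)$ we have $|U|-1=|D|=j\psi\ge8\psi$, contrary to Lemma 8.1.

For the other groups, consider the even integer
$$E=2\omega j=|D|-j\phi.$$
It satisfies $E\equiv|D|\pmod V$ and $\sqrt{|D|}<|E|<2|D|/(u-1)$.

*Suppose $T=L_4^\epsilon(q)$.* Write $c=q^2+\epsilon q+1$, so that $|D|=(q^4-1)c$. By (11) and Fact 5.3, $\pi\le q^2$. Thus $V\ge q^4$, $u\ge q^2$ and $|E|<2.4q^4$. Since $E+c$ is an odd multiple of $q^4$, we have $E=\pm q^4-c$.

Now $j$ divides $E$, so it is prime to $c$. It therefore divides both $q^4-1$ and $c\mp1$.

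- The upper sign gives $j\mid q+\epsilon$, contrary to $(q^4-1)_2\mid j$.
- The lower sign gives $j\mid\gcd(q^4-1,\,q^2+\epsilon q+2)$, which divides 16. Then $q\ne7$, because $32\mid7^4-1$, and so $q\ge13$. But $q^4<|E|\le2.1\sqrt{j|D|}<9q^3$, a contradiction.

*In the remaining cases* $|U|\ge7^9$. From $|U|\le2u\phi<2(u+\frac12)^3$ we obtain $u-1>0.78|U|^{1/3}$. Hence
$$|E|<3q^{2e}/|U|^{1/3}.$$
By (11), $V>|U|/q^e$, so the modulus in the following table divides $V$. The last column is a residue $E_0$ of $|D|$ for that modulus.

| $T$ | modulus | bound for $\lvert E\rvert$ | $E_0$ |
|---|---|---|---|
| $L_5^\epsilon$ | $q^6$ | $3q^{14/3}$ | $\epsilon q^5-\epsilon q^3-q^2-\epsilon q-1$ |
| $\mathrm P\Omega_8^+$ | $q^7$ | $3q^6$ | $q^6-q^4-2q^2-1$ |
| $\mathrm P\Omega_8^-$ | $q^7$ | $3q^6$ | $q^6-q^4-1$ |
| $\Omega_9$ | $q^8$ | $3q^{20/3}$ | $-q^4-q^2-1$ |
| $\mathrm P\Omega_{10}^\epsilon$ | $q^8$ | $3q^{22/3}$ | $-q^6-q^4-\epsilon q^3-q^2-1$ |
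| $\Omega_7$ | $pq^5$ | $3q^5$ | $-q^2-1$ |
| ${}^3D_4$ | $q^7$ | $3q^6$ | $(q^2-1)(q^4+1)$ |

Since $q\ge p\ge7$, in each row $|E|+|E_0|$ is smaller than the modulus. So $E=E_0$.

In the first five rows $E_0$ is odd, whereas $E$ is even. For $\Omega_7$ we have $|E_0|<\sqrt{|D|}$, again a contradiction. For ${}^3D_4$ we obtain
$$\frac{\phi}{2\omega}=\frac{|D|-E}{E}=\frac{q^8}{q^4+1}.$$
The outer fractions are both in lowest terms, so $\phi=q^8$. This is impossible because φ is not a square.

All cases are now exhausted, and Theorem A is proved. ∎
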